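\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{Def}{Definition}[section]
\newtheorem{Cor}[Def]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ha}{\mathscr{H}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The sharp regularity for $N$-rectifiability]{The sharp regularity for $N$-rectifiability of hypersurfaces of the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all $C^{1,\omega}_H$ surfaces in the first Heisenberg group are countably $N$-rectifiable if and only if the modulus of continuity $\omega$ satisfies $\int_0^1\omega(r)^{4/5}\,dr/r<\infty$. When the integral diverges, there is such a surface which meets every Lipschitz image of a subset of the vertical plane $N$ in a null set. As a corollary, rectifiability in the sense of Franchi, Serapioni and Serra Cassano does not imply rectifiability in the sense of Pauls.
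\end{abstract}

\maketitle

\section{Introduction}

This paper determines how regular a surface in the Heisenberg group must be to guarantee that it is covered, up to a null set, by Lipschitz images of subsets of a vertical plane. We begin with notation. The Heisenberg group $\Hy$ is $\R^3$ with the product
\[(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+xy').\]
The exponential coordinates of $(x,y,t)$ are $(x,y,t-xy/2)$. The horizontal bundle is spanned by the left invariant fields
\[X=\partial_x,\qquad Y=\partial_y+x\partial_t,\]
and we write $\nabla_Hf=(Xf,Yf)$. Let $d$ be the {\bf Carnot-Carath\'eodory metric} for which $X,Y$ are orthonormal, and let $\Ha^3$ be the associated Hausdorff measure. For $P=(x,y,t)$ and $P'=(x',y',t')$ put
\[V(P,P')=t'-t-\tfrac12(x+x')(y'-y).\]
The usual comparison with the Carnot gauge gives
\begin{equation}\label{gauge}
\begin{split}
d(P,P')&\approx|x'-x|+|y'-y|+|V(P,P')|^{1/2}\\
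&\approx|x'-x|+|y'-y|+|t'-t-x(y'-y)|^{1/2}.
\end{split}
\end{equation}
Here $A\lesssim B$ means $A\le CB$ with $C$ independent of the points and scales involved, and $A\approx B$ means $A\lesssim B\lesssim A$. Lebesgue measure is denoted by $|\cdot|$.

Let $N$ be the subgroup $\{x=0\}$. When $N$ is used as a parameter space we write its points as $(y,z)$, and we use the equivalent metric
\[d_N((y,z),(y',z'))=|y-y'|+|z-z'|^{1/2}.\]
The following notion of rectifiability is due to Pauls \cite{P}.

\begin{Def}
A set $S\subset\Hy$ is {\bf countably $N$-rectifiable} if there are countably many sets $E_i\subset N$ and Lipschitz maps $F_i:E_i\to\Hy$ with $\Ha^3(S\setminus\bigcup_iF_i(E_i))=0$. It is {\bf purely $N$-unrectifiable} if $\Ha^3(S\cap F(E))=0$ for every $E\subset N$ and every Lipschitz map $F:E\to\Hy$.
\end{Def}

Franchi, Serapioni and Serra Cassano \cite{FSSC} use level sets in place of images. By a {\bf modulus} we mean a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. Note that $\omega(\Lambda r)\le\Lambda\omega(r)$ for $\Lambda\ge1$.

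\begin{Def}\label{surf}
A set $S\subset\Hy$ is a {\bf $C^1_H$ surface} if, near each of its points, it is the zero set of a continuous function $f$ for which $\nabla_Hf$ exists, is continuous and does not vanish. It is a {\bf $C^{1,\omega}_H$ surface} if $f$ can be chosen so that
\begin{equation}\label{modulus}
|\nabla_Hf(P)-\nabla_Hf(P')|\lesssim\omega(d(P,P')).
\end{equation}
A set is {\bf $\Hy$-rectifiable} if $\Ha^3$-almost all of it is covered by countably many $C^1_H$ surfaces.
\end{Def}

\begin{Def}
Let $U\subset\R^2$ be open. The {\bf intrinsic graph} of $\phi:U\to\R$ is the image of the map $\Phi(y,t)=(\phi(y,t),y,t)$. We call $\phi$ {\bf intrinsic Lipschitz} if, on $U$,
\begin{equation}\label{ilip}
|\phi(y',t')-\phi(y,t)|\lesssim|y'-y|+|t'-t-\phi(y,t)(y'-y)|^{1/2}.
\end{equation}
\end{Def}

Cole and Pauls \cite{CP} proved that Euclidean $C^1$ hypersurfaces of $\Hy$ are countably $N$-rectifiable. Bigolin and Vittone \cite{BV} showed that the parameterization near a noncharacteristic point is bi-Lipschitz. They also found a $C^1_H$ surface with a point near which no bi-Lipschitz parameterization by an \emph{open} subset of $N$ exists. The strongest earlier result known to us is that of Di Donato, F\"assler and Orponen \cite{DFO}. They proved rectifiability by bi-Lipschitz images for surfaces with H\"older continuous horizontal normal, in all Heisenberg groups. In $\Hy$ they also treated intrinsic Lipschitz functions which are H\"older continuous in $t$ with an exponent larger than $1/2$. They asked whether every intrinsic Lipschitz graph is rectifiable by Lipschitz images. (For the converse problem, see \cite{O}.)

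We find the exact threshold.

\begin{theorem}\label{main}
Let $\omega$ be a modulus. Every $C^{1,\omega}_H$ surface in $\Hy$ is countably $N$-rectifiable if and only if
\begin{equation}\label{cond}
\int_0^1\omega(r)^{4/5}\,\frac{dr}{r}<\infty .
\end{equation}
\end{theorem}

For example, if $\omega(r)=(\log\frac1r)^{-s}$ near $0$, the condition is $s>5/4$. In particular, Dini continuity of $\nabla_Hf$ is not enough. Each half of theorem \ref{main} holds in a stronger form.

\begin{theorem}\label{pos}
Suppose that $\omega$ satisfies \eqref{cond}. Let $\phi:U\to\R$ be intrinsic Lipschitz, with
\begin{equation}\label{vert}
|\phi(y,t)-\phi(y,t')|\lesssim|t-t'|^{1/2}\,\omega(|t-t'|^{1/2}).
\end{equation}
Then $\Ha^3$-almost all of the intrinsic graph of $\phi$ is covered by countably many bi-Lipschitz images of Borel subsets of $N$.
\end{theorem}

\begin{theorem}\label{neg}
Suppose that $\omega$ does not satisfy \eqref{cond}. Then there is an intrinsic Lipschitz function $\phi:\R^2\to\R$ whose intrinsic graph is a purely $N$-unrectifiable $C^{1,\omega}_H$ surface.
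\end{theorem}

The case $\omega(r)=r^\alpha$ of theorem \ref{pos} gives the rectifiability statements of \cite{DFO} in $\Hy$; we do not address their quantitative ``big pieces'' conclusion or the higher Heisenberg groups. The case $\omega(r)=r$ gives the theorem of \cite{CP}, since the characteristic locus of a $C^1$ hypersurface is $\Ha^3$-null \cite{B}. Theorem \ref{neg} answers the question of \cite{DFO} in the negative.

\begin{Cor}
There is an $\Hy$-rectifiable set, which is both a $C^1_H$ surface and an entire intrinsic Lipschitz graph, that is not countably $N$-rectifiable.
\end{Cor}

Antonelli and Le Donne \cite{AL} earlier found a smooth hypersurface, in a different Carnot group, which is purely unrectifiable in the sense of Pauls. Their example has uncountably many nonisomorphic tangent groups. In ours, every tangent group is isomorphic to $N$.

We now describe the proofs informally. A {\bf characteristic} of $\phi$ is a solution of $g'(y)=\phi(y,g(y))$; its graph lifts under $\Phi$ to a horizontal curve. The map of Cole and Pauls sends the lines $z=\text{const}$ to characteristics. Below $C^1$ regularity, the spacing between characteristics becomes distorted. If $\epsilon=\omega(r)$, three characteristics with equal spacing $r^2$ can become unequally spaced by $\delta r^2$ in time $\delta r/\epsilon$. We may repair this by moving the middle curve back to the midpoint. The jump is compatible with the Lipschitz condition if we delete a time interval of length $\delta^{1/2}r$, which is a proportion $\epsilon\delta^{-1/2}$ of the domain. Over all dyadic scales, the deleted proportions should be summable. The distortions $\delta$ are martingale differences, so they need only be square summable. The two costs $\epsilon\delta^{-1/2}$ and $\delta^2$ agree when $\delta=\epsilon^{2/5}$, and both then equal $\epsilon^{4/5}$. For theorem \ref{neg} we build a surface which distorts its characteristics at the maximal rate, and show that every Lipschitz map must pay one of these two costs.

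Several ingredients come from earlier work. Deleting gaps at all scales to build bi-Lipschitz maps is the method of Le Donne and Young \cite{LY} and of \cite{DFO}. Our surface is a variant of the bumpy surfaces of Naor and Young \cite{NY}, in which each layer of bumps follows the characteristics of the previous layers. Lemma \ref{square} is a form of the square function estimate of Dorronsoro and Jones \cite{D,J}. Claim \ref{exists} follows the pattern of Kirchheim's decomposition of Lipschitz maps \cite{K} and uses an argument of L.~C.~Young \cite{Y}; see \cite{MST} for a related use of such arguments in $\Hy$. We prove each of these in the form that we need.

\section{Proof of theorem \ref{main}}

Rotations about the vertical axis, in exponential coordinates, are isometric automorphisms. So near a given point of a $C^{1,\omega}_H$ surface we may assume that $Xf>0$.

\begin{claim}\label{graph}
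Let $f$ be as in definition \ref{surf}, satisfying \eqref{modulus}. Near a zero of $f$ at which $Xf>0$, the set $\{f=0\}$ is the intrinsic graph of a function $\phi$ satisfying \eqref{ilip} and \eqref{vert}. Any three points of this graph with mutual distances at most $r$ satisfy
\begin{equation}\label{area}
|V(P,P')+V(P',P'')-V(P,P'')|\lesssim r^2\omega(r).
\end{equation}
If $f$ is defined on all of $\Hy$, with $\nabla_Hf$ bounded, $Xf\ge1/2$ and \eqref{modulus} valid everywhere, then $\phi$ is defined on $\R^2$ and these estimates are global.
\end{claim}

\begin{proof}
We work in a neighborhood where $\nabla_Hf$ is bounded and $\partial_xf=Xf\ge c>0$. The zero set is then locally the intrinsic graph of a continuous function $\phi$. Any two points $P,P'$ are joined by six segments of integral curves of $\pm X$ and $\pm Y$, of total length $\lesssim d(P,P')$: two to adjust $x$ and $y$, and four to form a commutator. Integrating along this path gives, on a smaller neighborhood, $|f(P')-f(P)|\lesssim d(P,P')$ and
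\begin{equation}\label{taylor}
|f(P')-f(P)-\nabla_Hf(P)\cdot(x'-x,y'-y)|\lesssim d(P,P')\,\omega(d(P,P')).
\end{equation}
Take $P=\Phi(y,t)$ and $P'=(\phi(y,t),y',t')$. Then
\[c\,|\phi(y',t')-\phi(y,t)|\le|f(P')|=|f(P')-f(P)|.\]
With \eqref{gauge}, the Lipschitz bound on $f$ gives \eqref{ilip}. When $y=y'$, \eqref{taylor} gives \eqref{vert}.

The left side of \eqref{area} equals $\frac12|(x'-x)(y''-y)-(x''-x)(y'-y)|$. Put $\kappa=-Yf(P)/Xf(P)$. By \eqref{taylor} we have $x'-x=\kappa(y'-y)+O(r\omega(r))$, and likewise for $P''$. This gives \eqref{area}. In the global case there is no need to restrict to a neighborhood.
\end{proof}

For an intrinsic Lipschitz $\phi$ and points $p=(y,t)$, $p'=(y',t')$ of $U$, define the metric $d_\phi(p,p')=d(\Phi(p),\Phi(p'))$. By \eqref{gauge} and \eqref{ilip},
\begin{equation}\label{dphi}
d_\phi(p,p')\approx|y'-y|+|t'-t-\phi(p)(y'-y)|^{1/2}.
\end{equation}
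Small $d_\phi$-balls of radius $r$ therefore have area $\approx r^3$, and so
\begin{equation}\label{measure}
\Ha^3(\Phi(A))\approx|A|\qquad\text{for Borel sets }A\subset U.
\end{equation}

If \eqref{cond} holds, claim \ref{graph} covers a $C^{1,\omega}_H$ surface by countably many rotated graphs to which theorem \ref{pos} applies. If \eqref{cond} fails, the surface of theorem \ref{neg} has positive measure by \eqref{measure}, so it is not countably $N$-rectifiable. Thus theorem \ref{main} and its corollary follow from theorems \ref{pos} and \ref{neg}.

The proofs of both theorems use the next lemma. Its case $a=0$ is well known; see \cite{BCS}.

\begin{lemma}\label{curve}
Let $\phi$ be intrinsic Lipschitz. Let $g$ be a $C^1$ function on an interval, with graph in $U$ and $|g'(y)-\phi(y,g(y))|\le a$. Then
\[d_\phi((y,g(y)),(y',g(y')))\lesssim|y-y'|+a.\]
In particular, the derivatives of characteristics are Lipschitz, with a uniform constant.
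\end{lemma}

\begin{proof}
Let $l=|y-y'|$, and let $m$ be the maximum of $|\phi(s,g(s))-\phi(y,g(y))|$ for $s$ between $y$ and $y'$. For such $s$,
\[|g(s)-g(y)-\phi(y,g(y))(s-y)|\le(m+a)l.\]
By \eqref{ilip}, $m\lesssim l+\sqrt{(m+a)l}$, and hence $m\lesssim l+a$. Now apply \eqref{dphi}.
\end{proof}

\section{Proof of theorem \ref{pos}}

The function $\phi$ is continuous. By Peano's theorem, $U$ is covered by countably many compact regions $R\subset U$, each lying between two characteristics $g_0<g_1$. Translations in $y$ are isometries, so it suffices to treat
\[R=\{(y,t):0\le y\le b,\ g_0(y)\le t\le g_1(y)\},\qquad b\le1.\]
Normalize $\omega(1)=1$ and put $\sigma(s)=\sqrt s\,\omega(\sqrt s)$. Then $\sigma(\Lambda s)\le(1+\Lambda)\sigma(s)$ for all $\Lambda\ge0$. For $k\ge0$ let
\[\delta_k=\omega(2^{-k/2})^{2/5},\qquad\rho_k=(2^{-k}\delta_k)^{1/2},\]
and let $\ell_k$ be the largest integer power of $2$ not exceeding $\rho_k/\delta_k^2$. By \eqref{cond}, $\sum\delta_k^2<\infty$. Concavity gives $2^{-1/5}\delta_k\le\delta_{k+1}\le\delta_k$. It follows that $\rho_{k+1}\ge\rho_k/2$, and that $\ell_k$ is nonincreasing and tends to $0$. Also $\ell_0=1$, and
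\begin{equation}\label{param}
\sigma(2^{-k})\le\rho_k,\qquad \ell_k\,\sigma(2^{-k})\le\rho_k^2=2^{-k}\delta_k.
\end{equation}
We call the nonempty sets $[i\ell_k,(i+1)\ell_k)\cap[0,b)$, $i\in\Z$, the {\bf $k$-cells}. Every $(k+1)$-cell lies in a $k$-cell.

We define $h(y,z)$ for $y\in[0,b)$ and dyadic $z\in[0,1]$, starting from $h(\cdot,0)=g_0$ and $h(\cdot,1)=g_1$. Suppose that $h$ is defined for $z\in2^{-k}\Z\cap[0,1]$, is nondecreasing in $z$, and that each $h(\cdot,z)$ is a characteristic on each $k$-cell. Let $z_-<z_+$ be consecutive points of this grid, with midpoint $z_0$. On each $k$-cell, let $h(\cdot,z_0)$ be a characteristic which stays between $h(\cdot,z_-)$ and $h(\cdot,z_+)$ and equals their average at the left endpoint of the cell. To obtain one, apply Peano's theorem with the second argument of $\phi$ truncated to $[h(y,z_-),h(y,z_+)]$. The solution cannot leave this interval, because its distance to the interval would be locally constant while it was outside. This completes the induction.

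Let $h_k(y,\cdot)$ be the piecewise affine interpolant of $h(y,\cdot)$ on the grid $2^{-k}\Z\cap[0,1]$, and let $J_k=\partial_zh_k\ge0$.

\begin{claim}\label{limit}
For each $y$, the functions $h_k(y,\cdot)$ converge uniformly to a nondecreasing, absolutely continuous function $h(y,\cdot)$ from $[0,1]$ onto $[g_0(y),g_1(y)]$. For nondyadic $z$,
\begin{equation}\label{tail}
|h(y,z)-h_k(y,z)|\lesssim\rho_k^2\,(1+J_k(y,z)),
\end{equation}
and $1+J_k(y,z)\approx1+J_k(y',z)$ whenever $y$ and $y'$ lie in the same $k$-cell.
\end{claim}

\begin{proof}
Fix a $k$-cell and $z\in(z_-,z_+)$ as above. By \eqref{vert}, the derivatives of the three curves $h(\cdot,z_-)$, $h(\cdot,z_0)$, $h(\cdot,z_+)$ differ by
\[\lesssim\sigma(2^{-k}J_k)\le(1+J_k)\,\sigma(2^{-k}).\]
Using the outer two curves and \eqref{param}, we get $|\partial_y\log(1+J_k)|\lesssim\delta_k/\ell_k$. This proves the last assertion. Now integrate the derivative of $h(\cdot,z_0)-\frac12(h(\cdot,z_-)+h(\cdot,z_+))$ from the left endpoint of the cell. The result is
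\begin{equation}\label{incr}
|h_{k+1}-h_k|\lesssim2^{-k}\delta_k(1+J_k),\qquad|J_{k+1}-J_k|\le C\delta_k(1+J_k).
\end{equation}
On $(z_-,z_+)$ the function $J_k(y,\cdot)$ is constant and $J_{k+1}-J_k$ has mean zero. So these differences are orthogonal in $L^2(0,1)$, and
\[\int_0^1(1+J_{k+1})^2\,dz\le(1+C^2\delta_k^2)\int_0^1(1+J_k)^2\,dz.\]
Since $\sum\delta_k^2<\infty$, the sequence $J_k(y,\cdot)$ converges in $L^2$. This proves the first assertion. Finally, $1+C\delta_j\le3/2$ for all but finitely many $j$, so $1+J_j\lesssim(3/2)^{j-k}(1+J_k)$ for $j\ge k$. Summing the first estimate in \eqref{incr} gives \eqref{tail}.
\end{proof}

Our parameterization is $\Phi\circ\Psi$, where
\[\Psi(y,z)=(y,h(y,z)).\]
For an integer $M\ge1$, let $E_M$ be the Borel set of points $(y,z)\in(0,b)\times(0,1)$, with $z$ nondyadic, such that
\begin{itemize}
\item[(i)] $\dist(y,\ell_k\Z)\ge\rho_k/M$ for all $k\ge0$;
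\item[(ii)] $M^{-1}|z-z'|\le|h(y,z)-h(y,z')|\le M|z-z'|$ for all $z'\in[0,1]$.
\end{itemize}
The set of $y\in(0,b)$ violating (i) has measure at most $\sum_k2\rho_k/(M\ell_k)\le4M^{-1}\sum_k\delta_k^2$. So almost every $y$ satisfies (i) for all large $M$. By monotonicity, (ii) holds for all large $M$ whenever $\partial_zh(y,z)$ exists and lies in $(0,\infty)$. By absolute continuity, $h(y,\cdot)$ maps the remaining $z$ to a null set. The sets $\Psi(E_M)$ are analytic, hence measurable, and Fubini's theorem shows that they cover almost all of $R$.

It remains to show that $\Psi:(E_M,d_N)\to(R,d_\phi)$ is bi-Lipschitz. Constants may now depend on $M$. We need one estimate.

\begin{claim}\label{horiz}
If $(y,z)\in E_M$ and $y'\in[0,b)$, then $d_\phi(\Psi(y,z),\Psi(y',z))\lesssim|y-y'|$.
\end{claim}

Assume this, and let $w=(y,z)$ and $w'=(y',z')$ lie in $E_M$. Condition (ii) at $w'$ gives $d_\phi(\Psi(y',z),\Psi(w'))\approx|z-z'|^{1/2}$. By the triangle inequality,
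\[d_\phi(\Psi(w),\Psi(w'))\lesssim d_N(w,w'),\qquad|z-z'|^{1/2}\lesssim d_\phi(\Psi(w),\Psi(w'))+|y-y'|.\]
Also $|y-y'|\lesssim d_\phi(\Psi(w),\Psi(w'))$ by \eqref{dphi}. So $\Psi$ is bi-Lipschitz on $E_M$, and theorem \ref{pos} follows from \eqref{measure}.

\begin{proof}[Proof of claim \ref{horiz}]
Let $l=|y-y'|>0$, and let $k\ge0$ be the largest index for which $y$ and $y'$ share a $k$-cell. A point of $\ell_{k+1}\Z$ lies between them, so (i) gives $\rho_k\le2\rho_{k+1}\le2Ml$. By (ii), $J_k(y,z)\le M$. Claim \ref{limit} then shows that $|h-h_k|\lesssim\rho_k^2$ at both $(y,z)$ and $(y',z)$.

On the cell, $h_k(\cdot,z)$ is a fixed convex combination of two characteristics, so its derivative is Lipschitz by lemma \ref{curve}. At time $y$ both characteristics are within $M2^{-k}$ of $h(y,z)$. Hence
\[|\partial_yh_k(y,z)-\phi(\Psi(y,z))|\lesssim\sigma(M2^{-k})\lesssim\rho_k.\]
Together these estimates give
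\[|h(y',z)-h(y,z)-\phi(\Psi(y,z))(y'-y)|\lesssim\rho_k^2+\rho_kl+l^2\lesssim l^2,\]
and the claim follows from \eqref{dphi}.
\end{proof}

\section{Proof of theorem \ref{neg}}

The notation of the previous section is no longer in force. Replace $\omega$ by its minimum with the modulus $\max(3,\log\frac1r)^{-5/4}$. The integral in \eqref{cond} still diverges. Indeed, if $c_n\ge0$ is nonincreasing and $\sum c_n=\infty$, then $\sum\min(c_n,1/n)=\infty$ by Cauchy's condensation test. We may therefore assume that
\begin{equation}\label{dini}
\int_0^1\omega(r)\,\frac{dr}r<\infty .
\end{equation}

\begin{claim}\label{scales}
There are integer powers of two $r_k\le1/4$, $k\ge1$, such that the numbers $\epsilon_k=\omega(r_k)$ and $L_k=r_k/\epsilon_k$ satisfy
\[r_{k+1}\le2^{-20}r_k,\qquad L_{k+1}\le2^{-10}L_k,\qquad\sum_k\epsilon_k^{4/5}=\infty,\]
and $\sum_k\epsilon_k$ is as small as we wish.
\end{claim}

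\begin{proof}
Call $n\ge0$ a record if $2^{n/2}\omega(2^{-n})\ge2^{j/2}\omega(2^{-j})$ for $0\le j\le n$. If $j$ is the last record not exceeding $n$, then $\omega(2^{-n})\le2^{-(n-j)/2}\omega(2^{-j})$. So the sum of $\omega(2^{-n})^{4/5}$ over the records diverges. It also diverges over the records $n_1<n_2<\cdots$ in some residue class modulo $20$. Put $r_k=2^{-n_k}$. Since $r_k^{1/2}/\epsilon_k$ is nonincreasing, $L_{k+1}\le2^{-10}L_k$. By \eqref{dini}, the smallness conditions hold after discarding finitely many terms.
\end{proof}

We take $\sum\epsilon_k\le1/4$; a further smallness requirement appears in the proof of claim \ref{regular}. Fix a smooth $1$-periodic function $\chi:\R\to[0,1]$ which vanishes near $\Z$ and equals $1$ on $[1/4,3/4]$. Let $\phi_0=0$. Given $\phi_{k-1}$, and $iL_k\le y<(i+1)L_k$ with $i\in\Z$, let $\tau_k(y,t)$ be the value at time $iL_k$ of the characteristic of $\phi_{k-1}$ through $(y,t)$. Thus, within each strip,
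\begin{equation}\label{transport}
(\partial_y+\phi_{k-1}\partial_t)\tau_k=0,\qquad\tau_k(iL_k,t)=t.
\end{equation}
Define smooth bounded functions
\[\psi_k=\epsilon_kr_k\,\chi(y/L_k)\sin(\tau_k/r_k^2),\qquad\phi_k=\phi_{k-1}+\psi_k.\]
Since $\sum_{j\ge k}|\psi_j|\le2\epsilon_kr_k$, the $\phi_k$ converge uniformly to a function $\phi$. Let $S$ be its intrinsic graph.

We record the bounds
\begin{gather}
|\partial_t\phi_{k-1}|\le\frac1{100L_k},\qquad|\partial_t^2\phi_{k-1}|\le\frac1{100L_kr_k^2},\label{b1}\\
e^{-1/100}\le\partial_t\tau_k\le e^{1/100},\qquad|\partial_t^2\tau_k|\le r_k^{-2},\label{b2}\\
|\partial_t\psi_k|\le\frac2{L_k},\qquad|\partial_t^2\psi_k|\le\frac5{L_kr_k^2}.\label{b3}
\end{gather}
They follow by induction. The characteristic $g$ of $\phi_{k-1}$ through $(y,t)$ satisfies the variational equations
\[\partial_tg=\exp\int\partial_t\phi_{k-1},\qquad\partial_t^2g=\partial_tg\int\partial_t^2\phi_{k-1}\,\partial_tg,\]
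where the integrals are taken along $g$ from time $y$. Hence \eqref{b1} implies \eqref{b2}, and \eqref{b2} implies \eqref{b3}. Summing \eqref{b3} over the indices up to $k$ gives \eqref{b1} for $k+1$, by claim \ref{scales}.

Theorem \ref{neg} is an immediate consequence of the next three claims.

\begin{claim}\label{regular}
$S$ is the zero set of a function $f:\Hy\to\R$ satisfying the global hypotheses of claim \ref{graph}. In particular, $S$ is a $C^{1,\omega}_H$ surface, $\phi$ is intrinsic Lipschitz, and \eqref{area} holds on $S$.
\end{claim}

\begin{claim}\label{exists}
If $S$ is not purely $N$-unrectifiable, then there are a compact set $K\subset\R^2$ with $|K|>0$ and a function $u:K\to\R$ such that, for all points of $K$,
\begin{equation}\label{u}
|u(p)-u(q)|\lesssim d_\phi(p,q)^2,\qquad|u(y,t)-u(y,t')|\ge|t-t'|.
\end{equation}
\end{claim}

\begin{claim}\label{none}
No such $K$ and $u$ exist.
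\end{claim}

We prove them in order.

\begin{proof}[Proof of claim \ref{regular}]
Fix a smooth function $\zeta$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Define on $\Hy$
\[\xi_k=x-\phi_{k-1}(y,t),\qquad f_k=\psi_k\,\zeta(\xi_k/r_k),\qquad f=x-\sum_kf_k.\]
The constants in this proof depend only on $\chi$ and $\zeta$. The function $f_k$ is supported in $U_k=\{|\xi_k|\le2r_k\}$. These sets decrease, since $|\xi_k|\le|\xi_{k+1}|+\epsilon_kr_k$.

Write $Y=(\partial_y+\phi_{k-1}\partial_t)+\xi_k\partial_t$. From \eqref{transport} we get
\[Y\tau_k=\xi_k\partial_t\tau_k,\qquad Y\partial_t\tau_k=-\partial_t\phi_{k-1}\,\partial_t\tau_k+\xi_k\partial_t^2\tau_k.\]
Moreover $X\psi_k=0$, and
\begin{equation}\label{Ypsi}
Y\psi_k=\epsilon_k^2\,\chi'\Big(\frac y{L_k}\Big)\sin\frac{\tau_k}{r_k^2}+\epsilon_k\,\frac{\xi_k}{r_k}\,\chi\Big(\frac y{L_k}\Big)\,\partial_t\tau_k\,\cos\frac{\tau_k}{r_k^2}.
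\end{equation}
So $|\nabla_H\psi_k|\lesssim\epsilon_k$ on $U_k$. Summing over the smaller indices gives $|\nabla_H\xi_k|\lesssim1$ on $U_k$. By this, \eqref{b1} and \eqref{b2}, each of $y/L_k$, $\tau_k/r_k^2$, $\xi_k/r_k$ and $\partial_t\tau_k$ has horizontal gradient $O(1/r_k)$ on $U_k$, within each strip. Differentiating \eqref{Ypsi} gives $|\nabla_H^2\psi_k|\lesssim1/L_k$ on $U_k$. Summing again gives $|\nabla_H^2\xi_k|\lesssim1/r_k$ there. The product rule now yields, on all of $\Hy$,
\begin{equation}\label{fk}
|\nabla_Hf_k|\lesssim\epsilon_k,\qquad|\nabla_H^2f_k|\lesssim1/L_k.
\end{equation}
Thus $\nabla_Hf$ is bounded and continuous, and $Xf\ge1/2$ if $\sum\epsilon_k$ is small enough. On $S$ we have $|\xi_k|\le2\epsilon_kr_k\le r_k$ for every $k$, so $f=0$ there. As $f$ is strictly increasing in $x$, its zero set is exactly $S$.

To prove \eqref{modulus} we refine the first bound in \eqref{fk} to
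\[|\nabla_Hf_j|\lesssim\epsilon_j^2+\epsilon_j\frac{|\xi_j|}{r_j}\lesssim\epsilon_j^2+\epsilon_j\frac{|x-\phi|}{r_j}.\]
The first inequality follows from \eqref{Ypsi} where $|\xi_j|<r_j$, and from \eqref{fk} elsewhere. Also $\nabla_Hf_j$ vanishes unless $|x-\phi|\le3r_j$. Summing a geometric series, we obtain $\sum_{j>k}|\nabla_Hf_j|\lesssim\epsilon_{k+1}$ everywhere, for all $k\ge0$. If $r=d(P,P')$ lies in $(r_{k+1},r_k]$, it follows that
\[|\nabla_Hf(P)-\nabla_Hf(P')|\lesssim\sum_{j\le k}\frac r{L_j}+\epsilon_{k+1}\lesssim\frac r{r_k}\,\omega(r_k)+\omega(r_{k+1})\le2\omega(r).\]
If $r>r_1$, the left side is $\lesssim\epsilon_1\le\omega(r)$.
\end{proof}

\begin{proof}[Proof of claim \ref{exists}]
Let $F:E\to\Hy$ be Lipschitz with $\Ha^3(S\cap F(E))>0$. Extend $F$ to the closure of $E$, and then restrict it to a large compact part of $F^{-1}(S)$. We may thus assume that $E$ is compact, $F(E)\subset S$ and $\Ha^3(F(E))>0$. Note that $F$ maps Lebesgue null sets to $\Ha^3$-null sets.

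Let $F_2$ be the $y$-coordinate of $F$, and put $W(w,w')=V(F(w),F(w'))$. Then $W$ is antisymmetric and $|W|\lesssim d_N^2$. By \eqref{area}, points of $E$ with mutual distances at most $r$ satisfy
\begin{equation}\label{add}
|W(w,w')+W(w',w'')-W(w,w'')|\lesssim r^2\omega(r).
\end{equation}

\emph{Step 1: partial derivatives.} We show that for almost every $w=(y,z)\in E$ there are numbers $\lambda(w)$ and $\mu(w)$ such that
\begin{equation}\label{partial}
\begin{gathered}
F_2(y+s,z)-F_2(w)=\lambda(w)s+o(s),\qquad W(w,(y+s,z))=o(s^2),\\
W(w,(y,z+s))=\mu(w)s+o(s),
\end{gathered}
\end{equation}
as $s\to0$ through values for which the points lie in $E$. The upper and lower limits of the relevant quotients are Borel functions, because $E$ is compact and $F$ is continuous. So we may argue on one line at a time.

Filling gaps by geodesics, extend $F(\cdot,z)$ to a Lipschitz curve $(\gamma_1,\gamma_2,\gamma_3)$ in $\Hy$. Then $\gamma_3'=\gamma_1\gamma_2'$ almost everywhere, and
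\[W(w,(y+s,z))=\int_y^{y+s}\Big(\gamma_1(v)-\frac{\gamma_1(y)+\gamma_1(y+s)}2\Big)\gamma_2'(v)\,dv.\]
The first line of \eqref{partial} therefore holds at every Lebesgue point of $(\gamma_1',\gamma_2')$.

For the second line, fix $y$, let $Z=\{z:(y,z)\in E\}$, and regard $W$ as a function on $Z\times Z$. Let $z_0<\dots<z_n$ lie in $Z$, and put $s=z_n-z_0$. If $n\ge2$, some index $0<i<n$ has $z_{i+1}-z_{i-1}\le2s/(n-1)$. Remove $z_i$, apply \eqref{add}, and repeat. This gives
\[\Big|\sum_{i=1}^nW(z_{i-1},z_i)-W(z_0,z_n)\Big|\lesssim s\,\omega^*(s),\qquad\omega^*(s)=\sum_{j\ge1}\frac{\omega(\sqrt{s/j})}j.\]
By \eqref{dini}, $\omega^*$ is finite and continuous, and $\omega^*(0)=0$. Choose increasing finite sets $Z_n\subset Z$ which contain $\min Z$ and have dense union. For $z\in Z_n$, let $g_n(z)$ be the sum of $W$ over consecutive pairs of $Z_n$ up to $z$. A subsequence of the $g_n$ converges pointwise on $\bigcup Z_n$ to a function $g$ with
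\[|g(z')-g(z)-W(z,z')|\lesssim|z'-z|\,\omega^*(|z'-z|).\]
So $g$ is Lipschitz. Extend it to a Lipschitz function on $\R$. The inequality persists on $Z$ by continuity, and we may take $\mu=g'(z)$ wherever this derivative exists. The functions $\lambda$ and $\mu$ are measurable and essentially bounded.

\emph{Step 2: a full expansion.} We show that for almost every $w\in E$, as $w'=(y',z')\to w$ in $E$ and with $r=d_N(w,w')$,
\begin{equation}\label{full}
\begin{gathered}
W(w,w')=\mu(w)(z'-z)+o(r^2),\\
|F_2(w')-F_2(w)-\lambda(w)(y'-y)|\le C|z'-z|^{1/2}+o(r).
\end{gathered}
\end{equation}
By the theorems of Lusin and Egorov, almost every $w$ is a density point, for $d_N$-balls, of a compact set $E'\subset E$ on which $\lambda,\mu$ are continuous and \eqref{partial} is uniform. For such $w$ there is a vector $v$ with $d_N(0,v)=o(r)$ for which
\[w_1=w+v,\qquad w_2=(y',z)+v,\qquad w_3=w'+v\]
all lie in $E'$. Indeed, for fixed $\eta>0$, the vectors in the ball of radius $\eta r$ about $0$ for which this fails have measure $o(r^3)$. Now \eqref{add} and \eqref{partial} give
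\[W(w,w')=W(w_1,w_2)+W(w_2,w_3)+o(r^2)=\mu(w)(z'-z)+o(r^2).\]
The same chain of points gives the second line of \eqref{full}, since $|F_2(w_3)-F_2(w_2)|\lesssim|z'-z|^{1/2}$.

\emph{Step 3: degenerate points.} Suppose that \eqref{full} holds at $w$ and $\lambda(w)\mu(w)=0$. Fix $\eta\in(0,1)$ and consider the box
\[Q=\{(y',z'):|y'-y|\le r,\ |z'-z|\le\eta r^2\}.\]
By \eqref{full}, the $y$-coordinates of $\Phi^{-1}F(Q\cap E)$ lie in an interval of length $\lesssim(|\lambda(w)|+\sqrt\eta+o(1))r$. For two points with the same $y$-coordinate, $V$ is the difference of the $t$-coordinates. So by \eqref{add} and \eqref{full}, each vertical section of this set has diameter $\lesssim(|\mu(w)|\eta+o(1))r^2$. Hence
\[|\Phi^{-1}F(Q\cap E)|\lesssim\sqrt\eta\,|Q|\]
for all small $r$, with a constant independent of $\eta$ and $w$. These boxes are the balls of a metric for which Lebesgue measure is doubling. By Vitali's covering theorem and \eqref{measure}, the image of the set of degenerate points has measure $\lesssim\sqrt\eta$. Since $\eta$ is arbitrary, this image is null.

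\emph{Step 4: the function $u$.} It follows that \eqref{full} holds with $\lambda\mu\neq0$ on a set of positive measure. At each point $w$ of this set, \eqref{full} and \eqref{gauge} provide an integer $m$ such that
\[d_N(w,w')\le m\big(|F_2(w')-F_2(w)|+|z'-z|^{1/2}\big),\qquad d_N(w,w')\le m\,d(F(w),F(w'))\]
for all $w'\in E$ with $d_N(w,w')<1/m$. For fixed $m$ this is a closed condition on $w$. So, for some $m$, it holds on a compact set $E''$ of positive measure and diameter less than $1/m$. The map $F$ is bi-Lipschitz on $E''$, so $K=\Phi^{-1}F(E'')$ has positive measure. Define $u(\Phi^{-1}F(y,z))=z$ for $(y,z)\in E''$. The second inequality above gives $|u(p)-u(q)|\le m^2d_\phi(p,q)^2$. If $F(w)=\Phi(y_0,t)$ and $F(w')=\Phi(y_0,t')$, the first gives
\[|t-t'|\lesssim d_N(w,w')^2\le m^2|z-z'|.\]
A constant multiple of $u$ therefore satisfies \eqref{u}.
\end{proof}

We turn to claim \ref{none}. Suppose that $K$ and $u$ satisfy \eqref{u}, with $K$ compact and $|K|>0$. Constants may now depend on $K$ and $u$. Set
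\[\delta_k=\epsilon_k^{2/5},\qquad\rho_k=\delta_k^{1/2}r_k,\qquad T_k=\delta_kL_k,\]
so that
\begin{equation}\label{rel}
\sum_k\delta_k^2=\infty,\qquad T_k=\rho_k/\delta_k^2,\qquad\epsilon_kr_kT_k=\delta_kr_k^2=\rho_k^2.
\end{equation}
We measure the two costs described in the introduction as follows. For $(y,t)\in K$ let
\[\beta_k(y,t)=r_k^{-2}\inf_{A}\,\sup\big\{|u(y,t')-A(t')|:(y,t')\in K,\ |t'-t|\le4r_k^2\big\},\]
where $A$ ranges over affine functions on $\R$. This function is upper semicontinuous. For $p\in\R^2$ let $D(p)$ be the $d_\phi$-distance from $p$ to $K$, and let
\[G_k=\frac D{\rho_k}\,\mathbf 1_{\{D\le\rho_k\}}.\]

\begin{lemma}\label{square}
$\displaystyle\sum_k\Big(\int_K\beta_k^2+\int_{\R^2}G_k\Big)<\infty$.
\end{lemma}

\begin{proof}
Since $\rho_{k+1}\le\rho_k/2$, we have $\sum_kG_k\le2$. This sum vanishes outside a bounded set, so it is integrable.

Fix $y$. By \eqref{u} and \eqref{dphi}, $u(y,\cdot)$ is Lipschitz on the corresponding section of $K$. Extend it to a Lipschitz function $g$ on $\R$ which is constant on each side of the convex hull of the section. Then $\|g'\|_2\lesssim1$, uniformly in $y$. For an interval $I$, let $|I|\beta(I)$ be the maximal deviation on $I$ of $g$ from its affine interpolant at the endpoints of $I$. Fix a translate of the dyadic grid, and let $c_J$ be the coefficients of $g'$ in its orthonormal Haar basis. Integrating the Haar expansion on a grid interval $I$ gives
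\[|I|^{1/2}\beta(I)\le\sum_{m\ge0}2^{-m/2}\Big(\sum_{J\subset I,\ |J|=2^{-m}|I|}c_J^2\Big)^{1/2}.\]
By Minkowski's inequality, $\sum_I|I|\beta(I)^2\lesssim\|g'\|_2^2$. For half of the translation parameters in $[0,1]$, the interval $[t-4r_k^2,t+4r_k^2]$ lies in a grid interval $I$ of length $16r_k^2$, and then $\beta_k(y,t)\le16\beta(I)$. Averaging over the translations gives $\sum_k\int\beta_k(y,t)^2\,dt\lesssim1$. Now integrate in $y$.
\end{proof}

For the next two lemmas, fix a large $k$ and drop it from the symbols $r,\epsilon,L,\delta,\rho,T,\beta,G$. Let $n\ge k$ be the largest index with $L_n\ge T$, and let $\Theta^s$ be the flow on $\R^2$ of the smooth field $\partial_y+\phi_n\partial_t$. By \eqref{b1} and \eqref{b3}, $|\partial_t\phi_n|\le3/T$. Therefore
\begin{equation}\label{jac}
e^{-3}\le\operatorname{Jac}\Theta^s\le e^3\qquad(0\le s\le T).
\end{equation}
Put $a=2\epsilon^2T$. By the choice of $n$ and by \eqref{rel},
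\begin{equation}\label{a}
|\phi-\phi_n|\le2\epsilon_{n+1}^2L_{n+1}\le a,\qquad a=2\delta^3\rho,\qquad aT=2\delta\rho^2.
\end{equation}
The first lemma says that $u$ can change appreciably along this flow only by crossing gaps in $K$.

\begin{lemma}\label{gaps}
If $k$ is large and both $p$ and $q=\Theta^T(p)$ lie in $K$, then
\[\min\Big(\frac{|u(p)-u(q)|}{\rho^2},\,1\Big)\lesssim\frac1\rho\int_0^TG(\Theta^sp)\,ds+\delta.\]
\end{lemma}

\begin{proof}
Write $\gamma(s)=\Theta^sp$ and $D(s)=D(\gamma(s))$. By lemma \ref{curve} and \eqref{a}, there is a constant $C_0$ with $d_\phi(\gamma(s),\gamma(s'))\le C_0(|s-s'|+a)$. Starting from $s_0=0$, define
\[l_i=\max\Big(a,\frac{D(s_i)}{4C_0}\Big),\qquad s_{i+1}=\min(T,s_i+l_i),\]
and stop on reaching $T$. Choose a point of $K$ nearest to each $\gamma(s_i)$. The first is $p$, the last is $q$, and the points chosen for $s_i$ and $s_{i+1}$ are at distance at most $12C_0l_i$. By \eqref{u},
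\[|u(p)-u(q)|\lesssim\sum_il_i^2.\]

Call a step short if $l_i=a$, and long otherwise. The short steps contribute at most $a(T+a)\lesssim\delta\rho^2$ to the sum. During a long step,
\[|D(s)-D(s_i)|\le2C_0l_i=D(s_i)/2.\]
Since $D(T)=0$, such a step does not reach $T$, so it has length $l_i$. If also $D(s_i)\le\rho/2$, then $D\le\rho$ throughout the step, and hence
\begin{equation}\label{long}
l_i^2\lesssim\rho\int_{s_i}^{s_{i+1}}G(\gamma(s))\,ds.
\end{equation}
This proves the lemma when $D(s_i)\le\rho/2$ for all $i$.

Otherwise, let $i$ be the first index with $D(s_{i+1})>\rho/2$. A short step ends with $D\le6C_0a$, which is less than $\rho/2$ for large $k$. So this step is long, and $\rho/3\le D(s_i)\le\rho/2$. Then \eqref{long} gives $\rho^{-1}\int_0^TG(\gamma(s))\,ds\gtrsim1$, and the lemma holds in this case too.
\end{proof}

The second lemma says that the flow destroys equal spacing. Let $R_k$ be the set of points $(y,t)$ for which the fractional part of $y/L$ lies in $[1/4,1/2]$ and $\sin(\tau_k(y,t)/r^2)\ge1/2$. For $p=(y,t)$ and $j\in\{-1,0,1\}$, put
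\[p_j=(y,\,t+j\pi r^2),\qquad\Theta^sp_j=(y+s,\,t_j(s)),\qquad q_j=\Theta^Tp_j.\]
For a triple of numbers $v_j$ we write $\Delta v_j=v_{-1}-2v_0+v_1$.

\begin{lemma}\label{signal}
If $k$ is large and $p\in R_k$, then
\[3r^2\le|t_{\pm1}(T)-t_0(T)|\le4r^2\qquad\text{and}\qquad\Delta t_j(T)\le-\rho^2.\]
\end{lemma}

\begin{proof}
Assume that $\delta\le1/200$. For $0\le s\le T$, the time $y+s$ stays in one strip, and $\chi((y+s)/L)=1$. Let $\theta_j(s)=\tau_k(\Theta^sp_j)/r^2$. By \eqref{transport} and \eqref{b2},
\[|\theta_j'|=r^{-2}\,|\phi_n-\phi_{k-1}|\,\partial_t\tau_k\le4/L.\]
So each $\theta_j$ changes by at most $4\delta\le0.02$. By \eqref{b2} again, $|\theta_{\pm1}(0)-\theta_0(0)\mp\pi|\le0.04$. Throughout $[0,T]$ we therefore have
\[\sin\theta_0\ge0.4,\qquad\sin\theta_{\pm1}\le-0.4,\qquad3r^2\le|t_{\pm1}-t_0|\le4r^2.\]
The derivative of $\Delta t_j(s)$ is $\Delta\phi_n(\Theta^sp_j)$. Split $\phi_n=\psi_k+\phi_{k-1}+(\phi_n-\phi_k)$. The first term contributes at most $-1.6\,\epsilon r$. By \eqref{b1}, the second contributes at most $8r^2/(100L)=0.08\,\epsilon r$. The third contributes at most $8\epsilon_{k+1}r_{k+1}\le0.01\,\epsilon r$. Since $\Delta t_j(0)=0$, we get $\Delta t_j(T)\le-\epsilon rT=-\rho^2$.
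\end{proof}

\begin{proof}[Proof of claim \ref{none}]
Since $\sum\delta_k^2=\infty$, lemma \ref{square} provides a sequence of indices $k\to\infty$ along which
\begin{equation}\label{good}
\int_K\beta^2+\int_{\R^2}G=o(\delta^2).
\end{equation}
All limits below are taken along this sequence.

The condition on $y$ in the definition of $R_k$ selects asymptotically a quarter of any fixed interval. By \eqref{b2}, for each $y$ the condition on $t$ selects asymptotically at least the proportion $e^{-1/50}/3$ of any fixed interval, uniformly in $y$. Approximating $K$ in measure by finite unions of rectangles, we obtain $\liminf|K\cap R_k|\ge|K|/20$.

The six maps $p\mapsto p_j$ and $p\mapsto q_j$ are diffeomorphisms which converge uniformly to the identity. Their Jacobians are at least $e^{-3}$ by \eqref{jac}. Under any one of them, the points of $K$ which leave $K$ land in a shrinking Euclidean neighborhood of $K$, with $K$ removed. As $K$ is compact, the measure of this set tends to $0$. Hence the set
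\[K_k=\{p\in R_k:\ p_j,q_j\in K\text{ for }j=-1,0,1\}\]
has measure at least $|K|/30$ for large $k$.

By \eqref{jac}, \eqref{good} and the identity $T/\rho=\delta^{-2}$, the integral over $p\in K_k$ of
\[\frac{\beta(p_0)^2+\beta(q_0)^2}{\delta^2}+\sum_{j=-1}^1\frac1\rho\int_0^TG(\Theta^sp_j)\,ds\]
tends to $0$. Choose $p\in K_k$, depending on $k$, so that this expression itself tends to $0$.

The points $p_j$ are equally spaced, so $|\Delta u(p_j)|\le4r^2\beta(p_0)=o(\delta r^2)=o(\rho^2)$. By lemma \ref{gaps}, $u(q_j)-u(p_j)=o(\rho^2)$ for each $j$. Therefore
\begin{equation}\label{small}
\Delta u(q_j)=o(\rho^2).
\end{equation}
On the other hand, $\beta(q_0)=o(\delta)$ and $|t_{\pm1}(T)-t_0(T)|\le4r^2$. So there is an affine function $A$ with $u(q_j)=A(t_j(T))+o(\rho^2)$ for each $j$. By \eqref{u} and lemma \ref{signal},
\[|u(q_1)-u(q_0)|\ge|t_1(T)-t_0(T)|\ge3r^2\ge3\rho^2,\]
so the slope of $A$ has absolute value at least $1-o(1)$. Lemma \ref{signal} now gives
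\[|\Delta u(q_j)|\ge|A'|\,|\Delta t_j(T)|-o(\rho^2)\ge(1-o(1))\rho^2.\]
This contradicts \eqref{small}. Claim \ref{none}, and with it theorem \ref{neg}, is proved.
\end{proof}

\end{document}
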